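\documentclass{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}

\newcommand{\R}{{\mathbb R}}
\newcommand{\Sp}{{\mathbb S}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\cR}{{\mathcal R}}
\newcommand{\cP}{{\mathcal P}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\bQ}{{\bf Q}}
\newcommand{\bK}{{\bf K}}
\newcommand{\bs}{\boldsymbol{\sigma}}
\newcommand{\fq}{{\mathfrak q}}
\newcommand{\fp}{{\mathfrak p}}
\newcommand{\pa}{\partial}
\newcommand{\ve}{\varepsilon}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\pf}[1]{\medskip\noindent{\bf #1.}\ }
\newcommand{\eop}{\hfill$\square$\medskip}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\title{\bf Final States for the Higgs Boson Equation in \\ the de~Sitter Model of Universe}
\author{Claude}
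\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\addtocounter{section}{-1}

\begin{abstract}
In this article we find the late-time behavior of large solutions, without symmetry, of the semilinear Klein--Gordon equation in the $(3+1)$-dimensional de~Sitter spacetime. For a coercive, analytic, energy-subcritical potential, every smooth solution converges in the frame of every comoving observer to a static solution. The limit is constant except for a countably $2$-rectifiable set of observers. For the Higgs potential above a sharp mass threshold, a generic solution resolves into the two vacua, joined by a kink along a smooth surface, and every closed surface occurs in this way.
\end{abstract}

\section{Introduction and Statement of Results}

In this paper we determine the final state of a self-interacting scalar field of arbitrary size in the de~Sitter model of the universe, and we describe the domain walls that survive the expansion.

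The de~Sitter spacetime is the basic model of an inflating universe. If the Hubble constant is equal to one, its line element in flat slicing is $ds^2=-dt^2+e^{2t}|dx|^2$, $x\in\R^3$. A field with potential $V$ on this background solves the Cauchy problem
\begin{equation}\label{KG}
\phi_{tt}+3\phi_t-e^{-2t}\Delta\phi=-V'(\phi),\qquad \phi(x,0)=\varphi_0(x),\quad \phi_t(x,0)=\varphi_1(x),
\end{equation}
where the mass term is included in $V$. The principal example is the Higgs boson equation,
\begin{equation}\label{Higgs}
-V'(\phi)=\mu^2\phi-\lambda\phi^3,\qquad V(\phi)=\frac\lambda4(\phi^2-\sigma^2)^2,\qquad \sigma=\frac{\mu}{\sqrt\lambda},\qquad \mu,\lambda>0.
\end{equation}
An observer at rest at $x$ is influenced only by the events $(x',t)$ with $|x'-x|\le e^{-t}$. The boundary of this region is the observer's horizon. Any two observers eventually lose contact, so they may settle in different vacua $\pm\sigma$. One has to find out whether they settle at all, and what lies between them.

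Yagdjian and Galstian \cite{YG} constructed the fundamental solutions for the principal part of (\ref{KG}) as a first step toward the nonlinear equation. Global existence and decay have since been proved for small perturbations of a stable constant state \cite{Y1,Baskin,N1,HV}. Nakamura also obtained large global solutions for defocusing powers \cite{N1} and studied the Cauchy problem around the vacuum of the quartic potential \cite{N2}. For (\ref{Higgs}), Yagdjian gave conditions under which a global solution must change sign \cite{Y2}. On the basis of computations, Balogh, Banda and Yagdjian \cite{BBY} conjectured that solutions stay smooth and converge to step functions whose values are equilibria of the Duffing equation, that is, $0$ and $\pm\sigma$.

Walls with symmetry have been studied in the physical literature. The function $K(e^tx_1)$ solves (\ref{KG}) if
\begin{equation}\label{ODE}
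(1-s^2)K''-4sK'=V'(K).
\end{equation}
For (\ref{Higgs}), Basu and Vilenkin \cite{BV} found numerically that a kink solution exists exactly when $\mu^2>4$. Dolgov, Godunov and Rudenko \cite{DGR} observed numerically that odd planar solutions approach it. Spherical bubbles are considered in \cite{VDK}, and the analogous existence threshold for the $(1+1)$-dimensional sine-Gordon equation is proved in \cite{Prabhu}. We know of no earlier theorem on the asymptotics of general large solutions for a potential with several wells.

We allow $\phi$ to take values in $\R^N$, and we write $V'$ and $V''$ for the gradient and the Hessian. Throughout the paper we assume that
\begin{equation}\label{V}
V \mbox{ is real analytic},\qquad u\cdot V'(u)\ge c|u|^2-C,\qquad |V''(u)|\le C(1+|u|^\alpha)
\end{equation}
with some $c,C>0$ and $0<\alpha<4$. The data $\Phi=(\varphi_0,\varphi_1)$ belong to the Fr\'echet space $\cD=C^\infty(\R^3)\times C^\infty(\R^3)$. Convergence in $C^\infty$ means locally uniform convergence of all derivatives. No smallness, symmetry or decay is required.

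The first theorem says that each observer sees the field become static.

\begin{theorem}\label{T1}
For every $\Phi\in\cD$ the problem (\ref{KG}) has a unique smooth solution on $\R^3\times[0,\infty)$. For every $x\in\R^3$ there is a real analytic solution $Q=Q_x$ of
\begin{equation}\label{static}
-\sum_{i,j=1}^3\pa_i\big((\delta_{ij}-y_iy_j)\pa_jQ\big)+V'(Q)=0,\qquad y\in\R^3,
\end{equation}
such that, as $t\to\infty$,
\[
\phi(x+e^{-t}y,t)\to Q_x(y),\qquad \phi_t(x+e^{-t}y,t)\to y\cdot\nabla Q_x(y)\qquad\mbox{in } C^\infty(\R^3_y).
\]
\end{theorem}

We classify the observers by the translation invariance of their limits. Set
\[
\Pi_x:=\{z\in\R^3;\ z\cdot\nabla Q_x\equiv0\},\qquad \Sigma_k:=\{x\in\R^3;\ \dim\Pi_x\le k\},\quad k=0,1,2.
\]
Thus $\Sigma_2$ is the set of all observers with a nonconstant limit.

\begin{theorem}\label{T2}
For every solution, $\Sigma_k$ is contained in a countable union of $k$-dimensional Lipschitz graphs; in particular, $\Sigma_0$ is countable. If $V''\ge-4$ everywhere, then $\Sigma_2$ is empty.
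\end{theorem}

Consequently $\lim_{t\to\infty}\phi(x,t)=Q_x(0)$ exists at every point, and it is a critical point of $V$ outside a set of Hausdorff dimension at most two. For (\ref{Higgs}) this proves, in the pointwise sense, the convergence to a step function conjectured in \cite{BBY}. The solution $K(e^tx_1)$ shows that both the dimension two and the constant $4$ are optimal.

For generic data of a real field, only the simplest static solutions appear. Recall that a residual set is one that contains a countable intersection of open dense sets.

\begin{theorem}\label{T3}
Let $N=1$. There is a residual set of data in $\cD$ for which the following holds at every $x\in\R^3$. Either $Q_x$ is a constant with $V''(Q_x)\ge-4$, or $Q_x(y)=q(y\cdot\nu)$ with $|\nu|=1$ and $q'>0$ on $(-1,1)$.
\end{theorem}

We now come to the main result, which concerns (\ref{Higgs}) with $N=1$ and $\mu^2>4$. By Proposition~\ref{Pkink}, the equation (\ref{ODE}) has exactly one solution $K$ that is analytic on $\R$ and has $K'>0$ on $(-1,1)$. It is odd, and $K(\pm\infty)=\pm\sigma$. For a given solution $\phi$ define
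\[
\Omega_\pm:=\{x;\ Q_x\equiv\pm\sigma\},\qquad \Gamma:=\{x;\ Q_x(y)=K(y\cdot\nu)\mbox{ for some }\nu\in\Sp^2\},\qquad \cR:=\Omega_+\cup\Gamma\cup\Omega_-.
\]
Put $d(x)=\pm\dist(x,\Gamma)$ on $\Omega_\pm\cup\Gamma$, where $\dist(x,\emptyset)=\infty$.

\begin{theorem}\label{T4}
Let $V$ be given by (\ref{Higgs}) with $\mu^2>4$.

{\rm (i)} For every solution the sets $\Omega_\pm$ and $\cR$ are open, and $\Gamma$ is an embedded $C^\infty$ surface, possibly empty, with $\Omega_+$ on one side and $\Omega_-$ on the other. Uniformly on compact subsets of $\cR$,
\begin{equation}\label{res}
\phi(x,t)-K\big(e^td(x)\big)\to0\qquad\mbox{as } t\to\infty.
\end{equation}

{\rm (ii)} For every $l>0$ the data for which $\cR\supset\{|x|\le l\}$ form an open dense subset of $\cD$. In particular, $\cR=\R^3$ for a residual set of data.
\end{theorem}

Thus a generic Higgs field resolves into vacua and kinks, and its walls have no junctions, edges or singular points. The last theorem shows that the walls satisfy no geometric equation.

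\begin{theorem}\label{T5}
Let $V$ be given by (\ref{Higgs}) with $\mu^2>4$, and let $\Omega\subset\R^3$ be a bounded open set with smooth boundary. Then there is a solution with $\Omega_+=\Omega$, $\Gamma=\pa\Omega$ and $\Omega_-=\R^3\setminus\overline\Omega$.
\end{theorem}

The proofs start from the energy of a single observer, which is dissipated only on the horizon. The same functional appears in the work of Merle and Zaag on blow-up at the conformal power \cite{MZ1}. Two facts are decisive. First, a bounded ancient solution that does not radiate through the horizon is static. This comes from the red-shift effect (cf.\ \cite{DR}): each derivative improves the decay, and this forces analyticity in space. Analyticity in time plays a similar role for damped waves in \cite{JL}. Second, every static solution other than those of Theorem~\ref{T3} has at least four unstable modes, while the observers form only a three-parameter family. We also adapt the convergence method of Simon \cite{Simon} and Haraux--Jendoubi \cite{HJ}, and the stratification argument of geometric measure theory \cite{White}. Our treatment of $\Gamma$ has analogs for blow-up surfaces in \cite{MZ2,CMZ}.

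The material is arranged in the following order. Section~\ref{S1} contains the uniform estimates, and Section~\ref{S2} treats ancient solutions. Theorems~\ref{T1}, \ref{T2} and \ref{T3} are proved in Sections~\ref{S3}, \ref{S4} and \ref{S5}. In Section~\ref{S6} we study the kink. Sections~\ref{S7} and \ref{S8} give the proofs of Theorems~\ref{T4} and \ref{T5}.

\section{The Frame of an Observer. Uniform Estimates}\label{S1}

After adding a constant to $V$ and decreasing $c$, we may assume that $V(u)\ge c|u|^2$. Let $B$ be the unit ball of $\R^3$, and let $\Lambda=y\cdot\nabla$. To the observer at $x$ we attach the pair $U_x=(u,v)$,
\begin{equation}\label{frame}
u(y,t)=\phi(x+e^{-t}y,t),\qquad v(y,t)=(\phi_t+\phi)(x+e^{-t}y,t).
\end{equation}
We write $U^\Phi_x$ when the data have to be indicated. Different observers are related by
\begin{equation}\label{shift}
U_{x+e^{-t}z}(y,t)=U_x(y+z,t).
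\end{equation}
With $f(u)=V'(u)-2u$, the equation (\ref{KG}) becomes the autonomous system
\begin{equation}\label{sys}
U_t=G(U):=AU-(0,f(u)),\qquad A(u,v):=(v-u-\Lambda u,\ \Delta u-2v-\Lambda v).
\end{equation}
If $U(y,t)$ solves (\ref{sys}), then so does $U(y+e^tz,t)$. The second order form of the system is
\begin{equation}\label{second}
u_{tt}+(2\Lambda+3)u_t+Lu+V'(u)=0,\qquad L:=-\Delta+\Lambda(\Lambda+3),
\end{equation}
and $L$ is the differential operator of (\ref{static}). Define
\[
E(U):=\int_B\Big(\frac12|v-u-\Lambda u|^2+\frac12\big(|\nabla u|^2-|\Lambda u|^2\big)+V(u)\Big)dy .
\]
Integration by parts with $L$ produces no boundary term, because $\sum_j(\delta_{ij}-y_iy_j)y_j=0$ on $\pa B$. Multiplying (\ref{second}) by $u_t$, we therefore get
\begin{equation}\label{flux}
\frac d{dt}E(U)=-\int_{\pa B}|u_t|^2 .
\end{equation}

On $\cH^k=H^k(B)\times H^{k-1}(B)$ we use equivalent Hilbert norms of a kind familiar from \cite{DS}:
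\[
\|U\|_1^2=\int_B(|\nabla u|^2+|v|^2)+\int_{\pa B}|u|^2,\qquad \|U\|_k^2=\sum_{|\beta|<k}\|\pa^\beta U\|_1^2 .
\]
The phase space is $\cH=\cH^2$, with the norm $\|\cdot\|=\|\cdot\|_2$. The solution of $U_t=AU$ is
\begin{equation}\label{free}
U(y,t)=(e^{-t}\psi,\ e^{-2t}\psi_\tau)(e^{-t}y,1-e^{-t}),\qquad \psi_{\tau\tau}=\Delta\psi,\quad (\psi,\psi_\tau)|_{\tau=0}=U(\cdot,0).
\end{equation}
By the finite speed of propagation, this formula defines a strongly continuous semigroup $e^{tA}$ on each $\cH^k$, with no boundary condition. The domain of its generator contains $\cH^{k+1}$. For smooth solutions of $U_t=AU$, with $r=|y|$,
\begin{align*}
\frac d{dt}\int_B(|\nabla u|^2+|v|^2)&=-\int_B(|\nabla u|^2+|v|^2)-\int_{\pa B}\big(|v-u_r|^2+|\nabla u|^2-|u_r|^2\big),\\
\frac d{dt}\int_{\pa B}|u|^2&=2\int_{\pa B}u\cdot(v-u_r-u)\le\int_{\pa B}\big(|v-u_r|^2-|u|^2\big).
\end{align*}
Hence $\langle AU,U\rangle_1\le-\frac12\|U\|_1^2$. Since $\pa_jA=(A-1)\pa_j$, it follows that
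\begin{equation}\label{red}
\pa^\beta e^{tA}=e^{-|\beta|t}e^{tA}\pa^\beta,\qquad \|e^{tA}U\|_k\le e^{-t/2}\|U\|_k .
\end{equation}

\begin{proposition}\label{Pbound}
The system (\ref{sys}) generates a global semiflow of smooth maps $S_t$ on $\cH^k$ for every $k\ge2$. The forward orbit of a bounded subset of $\cH^k$ is bounded in $\cH^k$.
\end{proposition}

\pf{Proof} The map $u\mapsto f(u)$ is smooth on $H^k(B)$, $k\ge2$, and Lipschitz on bounded sets. This gives local solutions that depend smoothly on the data, and (\ref{flux}) extends to them by density. It remains to prove the bounds. The constants below depend on a bound for the data.

By (\ref{flux}), the integrals $\int_BV(u)$ and $\int_B|u|^2$ are bounded. The quantity $\mathcal N=\frac12\|U\|_1^2+\int_BV(u)$ satisfies
\[
\mathcal N'\le-\frac12\|U\|_1^2+\int_B\big(2u\cdot v+3V(u)-u\cdot V'(u)\big)-\int_{\pa B}V(u)\le-\frac12\mathcal N+C .
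\]
Thus $\|U\|_1\le C$.

Next we use the Strichartz estimate $\|\psi\|_{L^4L^{12}}\le C\|(\psi,\psi_\tau)(0)\|_{\dot H^1\times L^2}$ for the free wave equation in $\R^3$ (see, e.g., \cite{Sogge}). By H\"older's inequality, $\|f(u)\|_{L^2}\le C(1+\|u\|_{L^6}\|u\|_{L^{12}}^\alpha)$. For an interval $I$ with $|I|\le1$, the formula (\ref{free}) and Duhamel's principle show that $X=\|u\|_{L^4(I;L^{12}(B))}$ obeys
\[
X\le C+C|I|^{1-\alpha/4}X^\alpha .
\]
A continuity argument bounds $X$ on intervals of a fixed small length, and hence on all intervals of length at most one.

Let $\frac1q=\frac12-\frac\alpha{12}$. Then $\|\nabla u\|_{L^q}\le\|\nabla u\|_{L^2}^{1-\alpha/4}\|\nabla u\|_{L^6}^{\alpha/4}$, so that
\[
\|f(u)\|_{H^1}\le C(1+\|u\|_{L^{12}}^\alpha)(1+\|U\|_2^{\alpha/4}).
\]
By (\ref{red}) and Duhamel's principle, $M=\sup_{[0,t]}\|U\|_2$ satisfies $M\le C+CM^{\alpha/4}$ with $C$ independent of $t$. Hence $M\le C$. Finally,
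\[
\|U(t)\|_{k+1}\le\|U(0)\|_{k+1}+C\sup_{[0,t]}\|f(u)\|_{H^k},
\]
which gives the higher bounds by induction. \eop

For each $x$ the proposition yields a smooth solution of (\ref{KG}) in $\{(x',t);\ |x'-x|\le e^{-t},\ t\ge0\}$. Each of these regions contains the backward light cones of its points, so the solutions agree on the overlaps. This proves the existence and uniqueness in Theorem~\ref{T1}. By (\ref{shift}), we also have
\begin{equation}\label{unif}
|\pa_y^\beta U^\Phi_x(y,t)|\le C_\beta\qquad\mbox{for } t\ge0,\ |y|\le e^t,
\end{equation}
uniformly for $x$ in a bounded subset of $\R^3$ and $\Phi$ in a bounded subset of $\cD$.

\section{Some Properties of Ancient Solutions}\label{S2}

By an {\it ancient solution} we mean a solution that is defined and bounded in $\cH$ for $t\le0$.

\begin{lemma}\label{Lan}
Let $f$ be any real analytic map of a Euclidean space into itself. Then every ancient solution of (\ref{sys}) is smooth, and $|\pa_y^\beta U|\le C^{|\beta|+1}|\beta|!$ on $\overline B\times(-\infty,0]$.
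\end{lemma}

\pf{Proof} By (\ref{red}),
\[
U(t)=-\int_{-\infty}^te^{(t-s)A}(0,f(u(s)))\,ds .
\]
This formula gains one derivative, so $U$ is bounded in every $\cH^k$. For $k\ge1$ put $a_k=\sup\|\pa_\nu^kU(t)\|/k!$, where the supremum is over $t\le0$ and all unit vectors $\nu$. The space $H^2(B)$ is an algebra, and by analyticity $\|f^{(m)}(u)\|_{H^2}\le C^{m}m!$ for $m\ge1$. Applying $\pa_\nu^k$ to the integral produces the factor $e^{-k(t-s)}$. The Fa\`a di Bruno formula then gives
\[
a_k\le\frac Ck\sum_{m=1}^kM^m\sum_{\substack{k_1+\dots+k_m=k\\ k_i\ge1}}a_{k_1}\cdots a_{k_m}
\]
with $C$ and $M$ independent of $k$. For $k$ larger than some $k_0$ we can absorb the term $m=1$ into the left side and replace the factor in front of the remaining sum by $1$. The equation
\[
b=\sum_{k=1}^{k_0}a_kz^k+\sum_{m\ge2}M^mb^m
\]
has an analytic solution $b=\sum_{k\ge1}b_kz^k$ near $z=0$, by the implicit function theorem. Induction shows that $a_k\le b_k\le C^k$. Polarization and the Sobolev embedding complete the proof. \eop

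In particular, the equilibria of $S_t$ are the pairs $\bQ=(Q,Q+\Lambda Q)$, where $Q$ is analytic on $\overline B$ and solves (\ref{static}) there.

\begin{proposition}\label{Prig}
Let $U$ be an ancient solution of (\ref{sys}), and let $W=(w,\tilde w)$ be an ancient solution of
\begin{equation}\label{lin}
W_t=AW-(0,f'(u)w).
\end{equation}
If $w=0$ on $\pa B\times(-\infty,0]$, then $W=0$. In particular, an ancient solution $U$ with constant energy is an equilibrium.
\end{proposition}

\pf{Proof} We apply Lemma~\ref{Lan} to the system for $(U,W)$, whose nonlinearity is $(f(u),f'(u)w)$. It shows that $w(\cdot,t)$ is analytic on $\overline B$, with derivatives bounded uniformly in $t$. In polar coordinates,
\[
w_{tt}+2rw_{rt}+3w_t+(r^2-1)w_{rr}+\Big(4r-\frac2r\Big)w_r-\frac1{r^2}\Delta_{\Sp^2}w+V''(u)w=0 .
\]
Suppose that $\pa_r^jw=0$ on $\pa B\times(-\infty,0]$ for $j\le k$. Apply $\pa_r^k$ and set $r=1$. For $g=\pa_r^{k+1}w|_{r=1}$ we obtain
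\[
g_t+(k+1)g=0 .
\]
Since $g$ is bounded as $t\to-\infty$, it vanishes. Thus $w$ vanishes to infinite order on $\pa B$, and analyticity gives $W=0$. For the last assertion take $W=U_t$ and use (\ref{flux}). \eop

The next lemma carries convergence across the horizon.

\begin{lemma}\label{Lext}
Let $\Phi_j\in\cD$ and $x_j\in\R^3$ be bounded sequences, and let $t_j\to\infty$. Suppose that $U^{\Phi_j}_{x_j}(t_j)$ converges in $\cH$ to an equilibrium $\bQ$. Then $\bQ$ extends analytically to $\R^3$, and the convergence holds in $C^\infty(\R^3)$.
\end{lemma}

\pf{Proof} By (\ref{unif}) and (\ref{sys}), every subsequence of $U^{\Phi_j}_{x_j}(y,t_j+t)$ has a further subsequence that converges in $C^\infty(\R^4)$. The limit $U$ solves (\ref{sys}), and it is bounded on $\R^4$ together with each of its $y$-derivatives. For every $z$, the function $U(y+e^tz,t)$ is therefore an ancient solution. By Lemma~\ref{Lan}, $U(\cdot,0)$ is analytic near $z$. Hence $U(\cdot,0)$ is the analytic continuation of $\bQ$ to $\R^3$, and it does not depend on the subsequence. \eop

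\section{Convergence to a Static Solution. Proof of Theorem \ref{T1}}\label{S3}

Fix an equilibrium $\bQ$, and let $A_QW=AW-(0,f'(Q)w)$. Set
\[
\fq(w):=\int_B\big(|\nabla w|^2-|\Lambda w|^2+V''(Q)w\cdot w\big),\qquad E_Q(W):=\frac12\int_B|\tilde w-w-\Lambda w|^2+\frac12\fq(w).
\]
As in (\ref{flux}), solutions of $W_t=A_QW$ satisfy
\begin{equation}\label{linflux}
\frac d{dt}E_Q(W)=-\int_{\pa B}|w_t|^2 .
\end{equation}

\begin{lemma}\label{Lspec}
There is an invariant decomposition $\cH=X_+\oplus X_0\oplus X_-$, with bounded projections $P_+,P_0,P_-$, such that $X_+$ and $X_0=\ker A_Q$ are finite-dimensional spaces of smooth functions. For some $\gamma>0$,
\[
\|e^{-tA_Q}P_+\|+\|e^{tA_Q}P_-\|\le Ce^{-\gamma t},\qquad t\ge0 .
\]
Moreover, for all $W\in\cH$,
\begin{equation}\label{obs}
\|W\|^2\le C\Big(\int_{\pa B}|w|^2+\|P_+W\|^2+\|P_-W\|^2\Big).
\end{equation}
\end{lemma}

\pf{Proof} We use two facts from \cite[Sec.~V.3]{EN}. A compact perturbation of the generator does not change the essential growth bound of a semigroup. To the right of any vertical line lying beyond this bound, the spectrum consists of finitely many eigenvalues of finite algebraic multiplicity, and on the complementary invariant subspace the semigroup obeys the corresponding exponential estimate.

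The operator $A_Q-A$ is compact on $\cH$. By (\ref{red}) we therefore get the decomposition, where $X_0$ is the spectral subspace of the imaginary axis.

A nonzero imaginary eigenvalue would give a nonconstant real periodic solution $W$. By (\ref{linflux}) it has $w_t=0$ on $\pa B$. Proposition~\ref{Prig} then gives $W_t=0$, a contradiction. The same proposition shows that $W\mapsto w|_{\pa B}$ is injective on $\ker A_Q$.

Suppose that $A_QW_1=W_0\in\ker A_Q$. Then $Lw_0+V''(Q)w_0=0$, so $w_0$ lies in the null space of $\fq$. Hence $E_Q$ is constant along the solution $W_1+tW_0$. By (\ref{linflux}), $w_0=0$ on $\pa B$, and so $W_0=0$. Thus $X_0=\ker A_Q$, and (\ref{obs}) follows from the injectivity of the trace.

The elements of $X_+\oplus X_0$ are values of ancient solutions of (\ref{lin}) with $u=Q$. They are smooth by Lemma~\ref{Lan}. \eop

We need an inequality of \L ojasiewicz--Simon type. Let $D(A)\subset\cH$ be the domain of $A$ with the graph norm.

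\begin{lemma}\label{LLoj}
There is $\theta\in(0,\frac12]$ such that $|E(U)-E(\bQ)|^{1-\theta}\le C\|G(U)\|$ for all $U$ near $\bQ$ in $D(A)$.
\end{lemma}

\pf{Proof} The components of $G(U)$ satisfy
\[
G_1=v-u-\Lambda u,\qquad G_2+(\Lambda+2)G_1=-Lu-V'(u).
\]
It follows that $\|DE(U)\|_{\cH^*}\le C\|G(U)\|$.

The map $U\mapsto G(U)+P_0(U-\bQ)$ is analytic from $D(A)$ to $\cH$. Its derivative at $\bQ$ is $A_Q+P_0$, which is invertible by Lemma~\ref{Lspec}. Let $\Psi$ be the analytic local inverse of this map, and set $F(z)=E(\Psi(z))$ for small $z\in X_0$.

For $z=P_0(U-\bQ)$ we have $U=\Psi(z+G(U))$, so $\|U-\Psi(z)\|_{D(A)}\le C\|G(U)\|$. Consequently $\|G\|\le C\|G(U)\|$ on the segment from $U$ to $\Psi(z)$. This gives
\[
|E(U)-F(z)|\le C\|G(U)\|^2,\qquad |\nabla F(z)|\le C\|G(U)\| .
\]
It remains to apply the \L ojasiewicz inequality $|F(z)-F(0)|^{1-\theta}\le C|\nabla F(z)|$ for an analytic function of finitely many variables. \eop

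\pf{Completion of the proof of Theorem \ref{T1}} The orbit $U=U_x$ is bounded in every $\cH^k$, and $E(U)$ decreases to a limit $E_\infty$. Every sequence of translates $U(t_j+\cdot)$, $t_j\to\infty$, has a subsequence that converges smoothly to an ancient solution of constant energy $E_\infty$. By Proposition~\ref{Prig}, this limit is an equilibrium. Hence $W:=U_t\to0$ in $\cH$.

Let $\bQ$ be one of the limits. Introduce the bounded quadratic form
\[
b(W)=\int_0^\infty\big(\|e^{sA_Q}P_-W\|^2-\|e^{-sA_Q}P_+W\|^2\big)ds ,
\]
for which $Db(W)A_QW=-\|P_-W\|^2-\|P_+W\|^2$. The function $H(t)=E(U)-E_\infty+b(W)$ tends to zero.

Suppose that $\|U-\bQ\|\le\delta$ on $[t_1,t_2]$. There $\|W_t-A_QW\|\le C\delta\|W\|$. Also $\|U-\bQ\|_3\le C\delta^{1/2}$ by interpolation. For small $\delta$, the relations (\ref{flux}), (\ref{obs}) and Lemma~\ref{LLoj} give
\[
H'\le-c\|W\|^2,\qquad |H|^{1-\theta}\le C\|W\|\qquad\mbox{on }[t_1,t_2].
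\]
Thus $\|W\|\le-C\frac d{dt}(|H|^\theta\operatorname{sgn}H)$ where $H\ne0$, and $W=0$ on any interval where $H=0$. Therefore
\[
\int_{t_1}^{t_2}\|U_t\|\,dt\le C\sup_{t\ge t_1}|H(t)|^\theta .
\]
Choose $t_1$ so large that the right side is less than $\delta/2$, and such that $\|U(t_1)-\bQ\|<\delta/2$. Then the orbit never leaves the ball of radius $\delta$, and it has finite length. So $U(t)\to\bQ$ in $\cH$. Lemma~\ref{Lext} gives the convergence in $C^\infty(\R^3)$, and (\ref{static}) holds on $\R^3$ by analytic continuation. \eop

\section{The Set of Defects. Proof of Theorem \ref{T2}}\label{S4}

Let $\Theta(x)=E(\bQ_x)$. By (\ref{flux}), $\Theta(x)\le E(U_x(t))$ for all $t$.

Fix $x$ and $z$. The function $\bQ_x(y+e^tz)$ is an ancient solution that tends to $\bQ_x$ as $t\to-\infty$. It is an equilibrium only if $z\in\Pi_x$. Proposition~\ref{Prig} therefore gives
\begin{equation}\label{drop}
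E\big(\bQ_x(\cdot+z)\big)<\Theta(x)\qquad\mbox{for } z\notin\Pi_x .
\end{equation}
For $x'$ near $x$ write $x'=x+e^{-t}z$ with $|z|=1$. By (\ref{shift}) and Theorem~\ref{T1},
\begin{equation}\label{drop2}
\Theta(x')\le E(U_{x'}(t))=E\big(\bQ_x(\cdot+z)\big)+o(1)\qquad\mbox{as } x'\to x .
\end{equation}

Now let $x\in\Sigma_k$. From a fixed countable dense family of $k$-dimensional subspaces choose $\Pi$ such that the compact set $\{z;\ |z|=1,\ \dist(z,\Pi)\ge\frac12\}$ does not meet $\Pi_x$. By (\ref{drop}) and (\ref{drop2}), there is an integer $j$ such that
\[
0<|x'-x|<\frac1j,\quad \dist(x'-x,\Pi)\ge\frac12|x'-x|\qquad\Longrightarrow\qquad\Theta(x')\le\Theta(x)-\frac1j .
\]
Divide $\Sigma_k$ into countably many pieces, on each of which $\Pi$ and $j$ are fixed, while the diameter and the oscillation of $\Theta$ are less than $1/j$. Any two points of one piece satisfy $\dist(x'-x,\Pi)\le\frac12|x'-x|$. So each piece lies in a Lipschitz graph over $\Pi$, and the first assertion follows.

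For the second assertion, and for later use, we pass to the sphere $\Sp^4=\{y_1^2+\dots+y_5^2=1\}$. Functions of $y=(y_1,y_2,y_3)\in\overline B$ are the functions on $\Sp^4$ that are invariant under rotations of $(y_4,y_5)$. We divide the surface measure by $2\pi$. For such functions,
\[
-\Delta_{\Sp^4}w=Lw,\qquad |\nabla_{\Sp^4}w|^2=|\nabla w|^2-|\Lambda w|^2,\qquad \int_{\Sp^4}w=\int_Bw .
\]
Hence an equilibrium solves $-\Delta_{\Sp^4}Q+V'(Q)=0$, and $\fq$ extends to $H^1(\Sp^4)$ as the quadratic form of $\mathcal L=-\Delta_{\Sp^4}+V''(Q)$. Applying the rotation fields $y_5\pa_j-y_j\pa_5$ to the equation, we find
\begin{equation}\label{Jacobi}
\mathcal L(y_5\,\pa_\nu Q)=0\qquad\mbox{for all }\nu\in\Sp^2 .
\end{equation}

Assume that $V''\ge-4$. The function $h=y_5\pa_\nu Q$ has mean zero. The first nonzero eigenvalue of $-\Delta_{\Sp^4}$ is $4$, and its eigenfunctions are linear. Thus
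\[
0=\fq(h)\ge\int_{\Sp^4}(V''(Q)+4)h\cdot h\ge0 .
\]
Equality forces $h$ to be linear, so $\pa_\nu Q$ is a constant vector $a$. It also forces $\frac{d^2}{ds^2}V(Q(0)+sa)=-4|a|^2$ for $|s|<1$. By analyticity this holds for all $s\in\R$. Since $V$ is bounded below, $a=0$. Hence every equilibrium is constant. \eop

\section{Unstable Modes and Generic Data. Proof of Theorem \ref{T3}}\label{S5}

From now on $N=1$.

\begin{lemma}\label{Lindex}
{\rm (a)} If $\fq$ is negative definite on an $m$-dimensional subspace of $H^2(B)$, then $\dim X_+\ge m$.

{\rm (b)} There is a subspace of $H^2(B)$ of dimension $\dim X_++\dim X_0$ on which $\fq\le0$.
\end{lemma}

\pf{Proof} The form $E_Q$ vanishes on $X_0$ and does not increase along the linear flow. Letting $t\to\pm\infty$, we see that $E_Q\ge0$ on $X_0\oplus X_-$ and $E_Q\le0$ on $X_+\oplus X_0$. The first inequality gives (a), because $E_Q(w,w+\Lambda w)=\frac12\fq(w)$. The second shows that, on $X_+\oplus X_0$, the map $W\mapsto w$ is injective and $\fq(w)\le0$. \eop

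\begin{proposition}\label{Pindex}
If $\dim X_+\le3$, then either $Q$ is a constant with $V''(Q)\ge-4$, or $Q=q(y\cdot\nu)$ with $q'>0$ on $(-1,1)$.
\end{proposition}

\pf{Proof} If $Q$ is constant and $V''(Q)<-4$, then $\fq$ is negative definite on the span of $1,y_1,y_2,y_3$. This is excluded by Lemma~\ref{Lindex}.

Let $Q$ be nonconstant. After a rotation it depends only on $y'=(y_1,\dots,y_k)$, $1\le k\le3$, and $\pa_1Q,\dots,\pa_kQ$ are linearly independent. For Lipschitz functions $\chi(y')$ define $\fp(\chi):=\fq(y_5\chi)$. Since $-\Delta_{\Sp^4}y_5=4y_5$, we have
\begin{equation}\label{pform}
\fp(\chi)=c_k\int_{|y'|<1}\big(|\nabla\chi|^2-|\Lambda\chi|^2+(4+V''(Q))\chi^2\big)(1-|y'|^2)^{\frac{5-k}2}dy',\qquad c_k>0 .
\end{equation}
By (\ref{Jacobi}), the functions $\pa_jQ$ belong to the null space of $\fp$.

We claim that $\fp\ge0$. Suppose that $\fp(\chi_0)<0$. Then $\fp\le0$ on the $(k+1)$-dimensional space $Y$ spanned by $\chi_0,\pa_1Q,\dots,\pa_kQ$. Put $\eta=(y_{k+1},\dots,y_5)$. From $|\nabla_{\Sp^4}(\eta/|\eta|)|^2=(4-k)/|\eta|^2$ we obtain
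\[
\sum_{i=k+1}^5|\nabla_{\Sp^4}(y_i\chi)|^2=|\nabla_{\Sp^4}(|\eta|\chi)|^2+(4-k)\chi^2 .
\]
By symmetry $\fq(y_i\chi)=\fp(\chi)$ for all $i>k$. Therefore
\[
\fq(|\eta|\chi)=(5-k)\fp(\chi)-(4-k)\int_{\Sp^4}\chi^2<0\qquad\mbox{for }\chi\in Y\setminus\{0\}.
\]
The $3-k$ functions $y_i\chi_0$ with $k<i\le3$ also have $\fq<0$. By parity they are $\fq$-orthogonal to each other and to $|\eta|Y$. Thus $\fq$ is negative definite on a space of dimension $(k+1)+(3-k)=4$. Its elements are invariant under rotations of $(y_4,y_5)$. Polynomials in $y_1,y_2,y_3$ are dense among the invariant functions in $H^1(\Sp^4)$, as one sees by averaging polynomials in five variables. So Lemma~\ref{Lindex} gives $\dim X_+\ge4$, and the claim follows.

Now let $\chi=\pa_\nu Q$, where $\nu\in\R^k$ is a unit vector. Then $\chi\not\equiv0$ and $\fp(|\chi|)=\fp(\chi)=0$. Hence $|\chi|$ minimizes (\ref{pform}), and it is a nonnegative weak solution of an elliptic equation in $\{|y'|<1\}$. By Harnack's inequality it has no zero there. If $k\ge2$, we could choose $\nu\perp\nabla Q(0)$ and get a contradiction. So $k=1$, and $\pa_1Q$ has a strict sign for $|y_1|<1$. \eop

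\begin{lemma}\label{Lcone}
For every equilibrium $\bQ$ there is $\delta>0$ with the following property. If $\|S_tU-\bQ\|\le\delta$ and $\|S_tU'-\bQ\|\le\delta$ for all $t\ge0$, then
\[
\|P_+(U-U')\|\le\|(1-P_+)(U-U')\| .
\]
\end{lemma}

\pf{Proof} The difference $Z=S_tU-S_tU'$ satisfies $Z_t=A_QZ+F$ with $\|F\|\le C\delta\|Z\|$. Since $Z$ is bounded, $P_+Z(t)=-\int_t^\infty e^{(t-s)A_Q}P_+F\,ds$. With $M=\sup_{t\ge0}e^{-\gamma t/2}\|Z(t)\|$, Lemma~\ref{Lspec} gives
\[
\|P_+Z(t)\|\le C\delta Me^{\gamma t/2},\qquad \|(1-P_+)Z(t)\|\le C\|(1-P_+)Z(0)\|+C\delta Me^{\gamma t/2}.
\]
For small $\delta$ it follows that $M\le C\|(1-P_+)Z(0)\|$. Now use the first inequality at $t=0$. \eop

\pf{Proof of Theorem \ref{T3}} Since $\cH$ is separable, the equilibria with $\dim X_+\ge4$ are covered by countably many open balls, each centered at such an equilibrium and with the radius given by Lemma~\ref{Lcone}. Fix one of these balls, with center $\bQ$ and radius $\delta$, and fix positive integers $T$ and $l$. Call $(\Phi,x)$ {\it trapped} if $\|U_x^\Phi(t)-\bQ\|\le\delta$ for all $t\ge T$. For a compact set $J\subset\R^3$, the set
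\[
\mathcal B(J)=\{\Phi\in\cD;\ (\Phi,x)\mbox{ is trapped for some }x\in J\}
\]
is closed. By Theorem~\ref{T1} and Proposition~\ref{Pindex}, it suffices to show that $\mathcal B(\{|x|\le l\})$ has no interior point.

Fix $\Phi_0$ and $x_0$. Extend the elements of a basis of $X_+$ smoothly to $\R^3$. By means of (\ref{frame}) with $x=x_0$, regard them as Cauchy data at time $T$ for the linearization of (\ref{KG}) about the solution with data $\Phi_0$. Solve this linear wave equation backward to $t=0$. We obtain a linear map $\iota:X_+\to\cD$ such that the derivative of $a\mapsto U_{x_0}^{\Phi_0+\iota a}(T)$ at $a=0$ is the inclusion $X_+\subset\cH$. Since $S_T$ is of class $C^1$, for any $\ve>0$ we have
\[
\big\|U_x^{\Phi+\iota a}(T)-U_{x'}^{\Phi+\iota a'}(T)-(a-a')\big\|\le\ve\|a-a'\|+C|x-x'|
\]
for all $\Phi$ near $\Phi_0$, all small $a,a'$, and all $x,x'$ in a small closed ball $J$ centered at $x_0$.

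Take $\ve$ small. If $(\Phi+\iota a,x)$ and $(\Phi+\iota a',x')$ are both trapped, then Lemma~\ref{Lcone} implies $\|a-a'\|\le C|x-x'|$. Hence the set of small $a$ with $\Phi+\iota a\in\mathcal B(J)$ is a Lipschitz image of a subset of $\R^3$. It has measure zero in $X_+$, because $\dim X_+\ge4$. So $\mathcal B(J)$ is nowhere dense in a neighborhood of $\Phi_0$.

Finitely many such balls $J$ cover $\{|x|\le l\}$. Therefore $\Phi_0$ is not an interior point of $\mathcal B(\{|x|\le l\})$. \eop

\section{Some Properties of the Kink}\label{S6}

In the rest of the paper $V$ is given by (\ref{Higgs}) and $\mu^2>4$. We write $K_\nu(y)=K(y\cdot\nu)$, and we denote by $\bK_\nu$ and $\pm\bs=\pm(\sigma,\sigma)$ the equilibria corresponding to $K_\nu$ and $\pm\sigma$. On $\Sp^4$ the kink is the equatorial solution of the Allen--Cahn equation, which is known in the elliptic theory \cite{CGGM}. We include proofs of the properties that we need.

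\begin{proposition}\label{Pkink}
{\rm (a)} The equation (\ref{ODE}) has exactly one solution $K\in C^\infty([-1,1])$ with $K'>0$ on $(-1,1)$.

{\rm (b)} This solution is odd, extends analytically to $\R$, and is positive for $s>0$. Moreover, $(s\pa_s)^j(K-\sigma)\to0$ as $s\to\infty$ for every $j\ge0$. In particular, $\bK_\nu(\cdot\pm R\nu)\to\pm\bs$ in $\cH$ as $R\to\infty$.

{\rm (c)} For $\bQ=\bK_\nu$, the space $X_+$ is spanned by the directional derivative $(\nu\cdot\nabla)\bK_\nu$, and $X_0$ is the tangent plane of the surface $\{\bK_{\nu'};\ \nu'\in\Sp^2\}$. For $\bQ=\pm\bs$ we have $X_+=X_0=\{0\}$.
\end{proposition}

\pf{Proof} We begin with a standard comparison argument (cf.\ \cite{BO}). Let $D_1\subset D_2$ be spherical caps in $\Sp^4$. Let $h_i\in C^2(\overline{D_i})$ be positive in $D_i$, vanish on $\pa D_i$, and solve $-\Delta_{\Sp^4}h+V'(h)=0$. By Hopf's lemma, $m=\sup_{D_1}h_1/h_2$ is finite. If $m>1$, then $g=mh_2-h_1\ge0$ satisfies
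\[
-\Delta_{\Sp^4}g+c\,g=\lambda(m^3-m)h_2^3>0
\]
with a bounded coefficient $c$. The strong maximum principle and Hopf's lemma give $g\ge\ve h_1$ for some $\ve>0$, contrary to the definition of $m$. Hence $h_1\le h_2$. If $D_1\ne D_2$ and the two boundaries touch, then Hopf's lemma for $h_2-h_1$ gives $|\nabla h_1|<|\nabla h_2|$ at the point of contact.

(a) Minimize $\int(\frac12|\nabla h|^2+V(h))$ over $H^1_0$ of the hemisphere $\{y_1>0\}$. Since $\mu^2>4$, a small multiple of $y_1$ has less energy than $0$. Replacing a minimizer $h$ by $\min(|h|,\sigma)$, we get a solution with $0<h<\sigma$. It is unique by comparison, so it depends only on $y_1$. Its odd reflection is a smooth solution on $\Sp^4$, and therefore has the form $K(y_1)$ with $K\in C^\infty([-1,1])$. From (\ref{ODE}),
\[
(1-s^2)^2K'(s)=-\int_s^1(1-r^2)V'(K(r))\,dr>0\qquad\mbox{for } 0\le s<1 .
\]

Let $q$ be any solution with $q'>0$ on $(-1,1)$. The maximum principle on $\Sp^4$ gives $|q|\le\sigma$. Since $\int_{\Sp^4}V'(q)=0$, the function $q$ has a zero $s_0\in(-1,1)$. Then $q$ on $\{y_1>s_0\}$ and $-q$ on $\{y_1<s_0\}$ are positive solutions with the same constant value of $|\nabla q|$ on the boundary. If $s_0\ne0$, move the smaller cap by an isometry so that it touches the larger one from inside. This contradicts the strict inequality above. So $s_0=0$, and $q=K$ by comparison.

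(b) By Lemma~\ref{Lan}, $K$ extends analytically past $s=\pm1$. In the variable $r$ defined by $s=\cosh r$, the equation is
\[
K_{rr}+3\coth r\,K_r+V'(K)=0 .
\]
The quantity $\frac12K_r^2+V(K)$ is nonincreasing, and its value at $s=1$ is less than $V(0)$. Hence $K$ exists for all $r>0$ and stays in a compact subset of $(0,\infty)$. Also $\int^\infty K_r^2\,dr<\infty$, and all $r$-derivatives are bounded. It follows that all these derivatives tend to zero. Then $V'(K)\to0$, so $K\to\sigma$.

(c) Let $\nu=(1,0,0)$ and $y_1=\cos\vartheta$. On spherical harmonics of degree $j$ in $(y_2,\dots,y_5)$, the operator $\mathcal L$ reduces to
\[
-\pa_\vartheta^2-3\cot\vartheta\,\pa_\vartheta+\frac{j(j+2)}{\sin^2\vartheta}+V''(K).
\]
For $j=1$, by (\ref{Jacobi}), the positive function $\sin\vartheta\,K'$ is an eigenfunction with eigenvalue zero. So zero is the lowest eigenvalue, and it is simple. Consequently all eigenvalues are positive for $j\ge2$.

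For $j=0$, the second eigenfunction changes sign exactly once, so by symmetry it is odd in $y_1$. On the hemisphere, $K$ is a positive Dirichlet eigenfunction of $-\Delta_{\Sp^4}+V'(K)/K$ with eigenvalue zero. Since $V''(K)-V'(K)/K=2\lambda K^2$, the form $\fq$ is positive on odd functions. So the second eigenvalue is positive.

Among the functions of $(y_1,y_2,y_3)$, the only eigenfunctions with a nonpositive eigenvalue are therefore the first one, $y_2K'$ and $y_3K'$. Lemma~\ref{Lindex}(b) gives $\dim X_++\dim X_0\le3$. On the other hand, $X_0$ contains the tangent plane. Differentiating the solutions $\bK_\nu(y+ce^t\nu)$ at $c=0$, we see that $(\nu\cdot\nabla)\bK_\nu$ is an eigenvector of $A_Q$ with eigenvalue $1$. This accounts for all three dimensions. For $Q=\pm\sigma$ the form $\fq$ is positive definite, and Lemma~\ref{Lindex}(b) applies again. \eop

\section{Resolution into Vacua and Walls. Proof of Theorem \ref{T4}}\label{S7}

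\begin{lemma}\label{Lstable}
Let $\nu_0\in\Sp^2$ and $\Xi=(\nu_0\cdot\nabla)\bK_{\nu_0}$. On a neighborhood of $\bK_{\nu_0}$ in $\cH$ there are $C^\infty$ maps $g$ into $\R$ and $\nu$ into $\Sp^2$, with $g(\bK_{\nu_0})=0$, $Dg(\bK_{\nu_0})\Xi=1$ and $\nu(\bK_{\nu_0})=\nu_0$, such that:

{\rm (a)} if $g(U)=0$, then $\|S_tU-\bK_{\nu(U)}\|\le Ce^{-\gamma t/2}$ for all $t\ge0$;

{\rm (b)} if an orbit $U(t)$ converges to $\bK_{\nu_0}$, then $g(U(t))=0$ for all large $t$.
\end{lemma}

\pf{Proof} We use the Lyapunov--Perron method at $\bQ=\bK_{\nu_0}$. Let $\mathcal Y$ be the space of continuous functions $W:[0,\infty)\to\cH$ with finite norm $\sup e^{\gamma t/2}\|W(t)\|$. Put
\[
F(\nu,W)=-\big(0,\ f(K_\nu+w)-f(K_\nu)-f'(K_{\nu_0})w\big).
\]
This is a polynomial in $w$ without a constant term. It defines a smooth map $\Sp^2\times\mathcal Y\to\mathcal Y$, and $D_WF(\nu_0,0)=0$. For $\xi\in X_-$ consider the equation
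\[
W(t)=e^{tA_Q}\xi+\int_0^te^{(t-s)A_Q}P_-F\,ds-\int_t^\infty e^{(t-s)A_Q}(P_0+P_+)F\,ds .
\]
By Lemma~\ref{Lspec} and the implicit function theorem, it has a small solution $W^{\nu,\xi}\in\mathcal Y$ that depends smoothly on $(\nu,\xi)$ near $(\nu_0,0)$. The sum $\bK_\nu+W^{\nu,\xi}$ solves (\ref{sys}). We have $W^{\nu,0}=0$, and the derivative of $\xi\mapsto W^{\nu_0,\xi}(0)$ at zero is the inclusion $X_-\subset\cH$. By Proposition~\ref{Pkink}(c), the map
\[
(\nu,\xi,g)\longmapsto\bK_\nu+W^{\nu,\xi}(0)+g\,\Xi
\]
is a diffeomorphism near $(\nu_0,0,0)$. Its inverse defines $g$ and $\nu$, and (a) holds.

To prove (b), let $U$ be a point of the orbit at a late time. Let $U'$ have the same coordinates $\nu,\xi$ as $U$, but $g=0$. Both forward orbits stay close to $\bQ$, and $U-U'\in X_+$. Lemma~\ref{Lcone} gives $U=U'$. \eop

\pf{Proof of Theorem \ref{T4}} {\it Step 1. The vacuum regions.} By Proposition~\ref{Pkink}(c), the equilibria $\pm\bs$ are exponentially stable. Given $\ve>0$, choose open balls $\cO_\pm\subset\cH$ centered at $\pm\bs$, whose orbits converge uniformly to $\pm\bs$ and satisfy $|u\mp\sigma|<\ve$ for all $t\ge0$. We have $x\in\Omega_\pm$ if and only if $U_x(t)\in\cO_\pm$ for some $t$. This is an open condition on $(\Phi,x)$, and (\ref{res}) holds locally uniformly in $\Omega_\pm$.

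By Proposition~\ref{Pkink}(b), we can fix $R$ such that $\bK_\nu(\cdot\pm R\nu)\in\cO_\pm$ for all $\nu$, and $|K(s)-\sigma|<\ve$ for $s\ge R$.

{\it Step 2. A surface of kinks.} Suppose that $Q_{x_0}=K_{\nu_0}$ for the data $\Phi_0$. For large $T$ the function $h_\Phi(x)=g(U_x^\Phi(T))$ is defined for $(\Phi,x)$ near $(\Phi_0,x_0)$. It is smooth in $x$, and its derivatives are continuous in $(\Phi,x)$. Lemma~\ref{Lstable}(b) gives $h_{\Phi_0}(x_0)=0$. By (\ref{shift}) and Theorem~\ref{T1},
\[
e^{-T}\nabla h_{\Phi_0}(x_0)=Dg(U_{x_0}(T))\nabla_yU_{x_0}(T)\longrightarrow Dg(\bK_{\nu_0})\nabla\bK_{\nu_0}=\nu_0\qquad\mbox{as }T\to\infty .
\]
Fix $T$ for which this gradient is nonzero. For $\Phi$ near $\Phi_0$, the zero set $\Gamma'_\Phi$ of $h_\Phi$ in a small ball about $x_0$ is a $C^\infty$ surface, and $\dist(x_0,\Gamma'_\Phi)\to0$ as $\Phi\to\Phi_0$. By Lemma~\ref{Lstable}(a),
\begin{equation}\label{onwall}
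\|U^\Phi_x(t)-\bK_{n(x)}\|\le Ce^{-\gamma(t-T)/2}\qquad\mbox{for } x\in\Gamma'_\Phi,\ t\ge T,
\end{equation}
where $n(x)=\nu(U^\Phi_x(T))$ tends to $\nu_0$ as $(\Phi,x)\to(\Phi_0,x_0)$.

The vector $n(x)$ is normal to $\Gamma'_\Phi$. Indeed, let $z$ be a tangent vector at $x$, and choose $x_t\in\Gamma'_\Phi$ with $e^t(x_t-x)\to z$. Then $\phi(x_t,t)\to K(0)=0$ by (\ref{onwall}) at $x_t$, while $\phi(x_t,t)\to K(z\cdot n(x))$ by Theorem~\ref{T1} at $x$. Hence $z\cdot n(x)=0$.

{\it Step 3. The two sides.} Let $(\Phi,x)$ be near $(\Phi_0,x_0)$, with $x\notin\Gamma'_\Phi$. If $x'$ is a nearest point of $\Gamma'_\Phi$, we can write
\[
x=x'\pm Re^{-t^*}n(x'),
\]
which defines a sign and a time $t^*=t^*(\Phi,x)$. Along any sequence $(\Phi,x)\to(\Phi_0,x_0)$ we have $t^*\to\infty$, and $U^\Phi_{x'}(t^*)\to\bK_{\nu_0}$ in $\cH$ by (\ref{onwall}). If the sign is fixed along the sequence, Lemma~\ref{Lext} and (\ref{shift}) give
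\[
U^\Phi_x(t^*)\longrightarrow\bK_{\nu_0}(\cdot\pm R\nu_0)\in\cO_\pm .
\]
Therefore $U^\Phi_x(t^*)\in\cO_\pm$ whenever $(\Phi,x)$ is sufficiently close to $(\Phi_0,x_0)$. So $\Gamma$ coincides with $\Gamma'_\Phi$ near $x_0$, and its two sides lie in $\Omega_+$ and $\Omega_-$. Together with Step~1, this shows that
\begin{equation}\label{open}
\{(\Phi,x);\ x\in\cR\mbox{ for the data }\Phi\}\quad\mbox{is open in }\cD\times\R^3 .
\end{equation}

{\it Step 4. Uniform convergence.} Keep $\Phi=\Phi_0$, and let $x_j\to x_0\in\Gamma$ and $t_j\to\infty$. Put $s_j=e^{t_j}d(x_j)$, and let $x_j'$ be the point of $\Gamma$ nearest to $x_j$. Then $\phi(x_j,t_j)$ is the first component of $U_{x_j'}(s_jn(x_j'),t_j)$. Along the indices with $|s_j|\le R$, Lemma~\ref{Lext} and (\ref{onwall}) give $\phi(x_j,t_j)-K(s_j)\to0$. For the other large indices we have $t_j>t^*(\Phi_0,x_j)$. By Step~3, both $\phi(x_j,t_j)$ and $K(s_j)$ are then within $\ve$ of $\sigma\operatorname{sgn}s_j$. Since $\ve$ is arbitrary, (\ref{res}) follows, and (i) is established.

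{\it Step 5. Generic data.} The openness in (ii) follows from (\ref{open}) and the compactness of the ball. Since $V''(0)=-\mu^2<-4$, Theorem~\ref{T3} and Proposition~\ref{Pkink}(a) show that $\cR=\R^3$ for a residual set of data. This set is dense by Baire's theorem. \eop

\section{Walls of Prescribed Shape. Proof of Theorem \ref{T5}}\label{S8}

In this section $d$ is the signed distance to $\pa\Omega$, positive in $\Omega$, and $s=e^td(x)$. Let $\zeta(x)$ be a cutoff function that equals one near $\pa\Omega$ and is supported in a tubular neighborhood of it. Set
\[
\phi_*=\zeta K(s)+(1-\zeta)\,\sigma\operatorname{sgn}d .
\]
Let $\cO_\pm$ be balls of radius $2\delta$ as in Step~1 above. By Proposition~\ref{Pkink}(b), we can fix $R\ge4$ such that the pair (\ref{frame}) formed from $\phi_*$ is within $\delta$ of $\pm\bs$ whenever $t\ge0$ and $\pm e^td(x)\ge R-2$.

\medskip
{\it Step 1. The linear problem.} Near $\pa\Omega$ we use the coordinates $(d,\xi)$, $\xi\in\pa\Omega$. Then $\Delta=\pa_d^2+\kappa(d,\xi)\pa_d+\Delta_d$, where $\Delta_d$ is the Laplacian of the parallel surface. For $\phi=p(s,\xi,t)$ the equation (\ref{KG}) reads
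\[
\cP(p):=(\pa_t+s\pa_s)^2p+3(\pa_t+s\pa_s)p-p_{ss}+V'(p)-e^{-t}\kappa\,p_s-e^{-2t}\Delta_dp=0,
\]
with $d=e^{-t}s$ in the coefficients. We work on the set $|s|\le R$, $t\ge T_0$, with $T_0$ large. Here $O(e^{-at})$ denotes a smooth function that satisfies this bound together with each of its derivatives in $(s,\xi,t)$. Let $\cP_0$ be the linearization of $\cP$ at $K(s)$, with the last two terms omitted.

We claim that, for $r=O(e^{-at})$ and $a'<a$, the equation $\cP_0w=r$ has a solution $w=O(e^{-a't})$. This equation is the system $W_t=A_KW+(0,r)$ for functions of the single variable $s$, with $\xi$ as a parameter. Consider it in $H^{k+1}(-R,R)\times H^k(-R,R)$, where $k>a$. Since $R\ge1$, the formula (\ref{free}) defines $e^{tA}$ on this space. By the energy inequality for the string equation, $e^{tA}$ multiplies the seminorm
\[
\big(\|\pa_s^{k+1}w\|_{L^2}^2+\|\pa_s^k\tilde w\|_{L^2}^2\big)^{1/2}
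\]
by at most $e^{-kt}$. The null space of this seminorm is finite-dimensional, and $A_K-A$ is compact. So the essential growth bound of $e^{tA_K}$ is at most $-k$.

Choose $b\in(a',a)$ such that no eigenvalue has real part $-b$. Let $P$ be the finite rank spectral projection for the eigenvalues with real part greater than $-b$. Then
\[
W(t)=\int_{T_0}^te^{(t-t')A_K}(1-P)(0,r(t'))\,dt'-\int_t^\infty e^{(t-t')A_K}P(0,r(t'))\,dt'
\]
is a solution with norm at most $Ce^{-bt}$. The projections for different $k$ are given by the same contour integral of the resolvent, so $W$ does not depend on $k$. Derivatives in $\xi$ commute with the formula, and derivatives in $t$ are estimated from the equation. This proves the claim.

\medskip
{\it Step 2. An approximate solution.} Let $p_0=K(s)$, so that $\cP(p_0)=O(e^{-t})$. Suppose that
\[
p_j-K=O(e^{-3t/4}),\qquad \cP(p_j)=O(e^{-(1+j/2)t}).
\]
Solve $\cP_0w_j=-\cP(p_j)$ with $w_j=O(e^{-(3/4+j/2)t})$, and put $p_{j+1}=p_j+w_j$. Each term of $\cP(p_{j+1})$ is a product of $w_j$, or of one of its derivatives, with a factor $O(e^{-3t/4})$. So the two bounds hold for $j+1$.

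As in Borel's lemma, multiply each $w_j$ by a cutoff in $t$ that vanishes up to a sufficiently late time, and sum the series. We obtain $p$ with $p-K=O(e^{-t/2})$ and $\cP(p)=O(e^{-mt})$ for every $m$. Take $\chi\in C_0^\infty(-R,R)$ with $\chi=1$ on $[1-R,R-1]$, and set
\[
\phi_a=\phi_*+\chi(s)(p-K),\qquad F=\chi(s)\cP(p).
\]
For large $t$, the function $\phi_a$ satisfies (\ref{KG}) with the error $F$ in the region $|s|\le R-1$.

\medskip
{\it Step 3. Removal of the error.} We use the variables (\ref{frame}) with $x=0$ and $y\in\R^3$. By (\ref{free}), $e^{tA}$ is a group on $H^k(\R^3)\times H^{k-1}(\R^3)$, with norm at most $C_ke^{C_k|t|}$. The function $\phi_a$ and its $y$-derivatives are bounded, and $F$ decays faster than any exponential in every $H^k(\R^3_y)$. Consider the equation
\[
W(t)=\int_t^\infty e^{(t-t')A}\big(0,\ f(\phi_a+w)-f(\phi_a)+F\big)\,dt' .
\]
If $m$ is large and then $T_1$ is large, the right side is a contraction of the unit ball of the norm $\sup_{t\ge T_1}e^{mt}\|W\|_{H^2\times H^1}$. By uniqueness, the fixed points for different $m$ agree for large $t$. So $W$ decays faster than any exponential. The integral gains one derivative, and hence the same is true in every $H^k\times H^{k-1}$. By the finite speed of propagation, applied to the iterates, $w$ is supported in a bounded set of points $x$. The function $\tilde\phi=\phi_a+w$ solves (\ref{KG}) exactly for $|s|\le R-1$, $t\ge T_1$.

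\medskip
{\it Step 4. The global solution.} The pair (\ref{frame}) formed from $\tilde\phi-\phi_*$ tends to zero in $\cH$, uniformly in $x$. Hence there is $T\ge T_1$ such that the pair formed from $\tilde\phi$ lies in $\cO_\pm$ whenever $t\ge T$ and $\pm e^td(x)\ge R-2$. Let $\phi$ be the solution of the Higgs equation that has the same Cauchy data as $\tilde\phi$ at $t=T$. It exists for $t\ge T$ by Proposition~\ref{Pbound}.

It also extends smoothly back to $t=0$. Indeed, $\phi+\sigma$ has compact support, and the energy
\[
\mathcal E=\int_{\R^3}\Big(\frac12\phi_t^2+\frac12e^{-2t}|\nabla\phi|^2+\frac\lambda4(\phi^2-\sigma^2)^2\Big)dx
\]
satisfies $|\mathcal E'|\le6\mathcal E$. This bounds $\phi+\sigma$ in $H^1$ on $[0,T]$. The inequality $\|h\|_{L^\infty}^2\le C\|h\|_{H^1}\|h\|_{H^2}$ and Gronwall's lemma then bound it in $H^2$, and hence in every $H^k$.

The region $\{|s|\le R-1,\ t\ge T\}$ contains the backward light cones of its points down to the time $T$. So $\phi=\tilde\phi$ there. For $x\in\pa\Omega$ this gives $Q_x=K_{\nabla d(x)}$. If $\pm e^Td(x)\ge R-2$, then $U_x(T)\in\cO_\pm$. If $0<\pm e^Td(x)<R-2$, choose $t>T$ with $\pm e^td(x)=R-2$. At that time the ball of radius $e^{-t}$ about $x$ lies in $\{|s|\le R-1\}$, so $U_x(t)\in\cO_\pm$. Thus $\Gamma=\pa\Omega$ and $\Omega_\pm=\{\pm d>0\}$. \eop

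\end{document}
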